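\documentclass[10pt]{amsart}
\usepackage{amssymb,geometry,esint}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,linktocpage]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lm}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbf{p}}
\DeclareMathOperator*{\osc}{osc}

\title[Gradient regularity for orthotropic diffusion]{Boundedness and H\"older continuity of the gradient\\ for orthotropic nonlinear diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K65, 35K67, 35B65, 35K92}
\keywords{Degenerate and singular parabolic equations, anisotropic operators, gradient regularity.}

\begin{document}

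\begin{abstract}
We study the orthotropic diffusion equation with one growth exponent for each coordinate direction. For arbitrary exponents larger than $1$, bounded local weak solutions are shown to be locally Lipschitz in space. Their spatial gradient is locally H\"older continuous if at most one exponent is smaller than $2$, and for all exponents in the plane. In particular, for $p>2$ and in every dimension, all local weak solutions of the parabolic orthotropic $p$-Laplace equation have a locally H\"older continuous gradient.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Aim of the paper}
Given $N\ge2$, an open set $\Omega\subset\R^N$, an open interval $I$ and exponents $\p=(p_1,\dots,p_N)\in(1,\infty)^N$, we are interested in the spatial gradient $\nabla u$ of local weak solutions of
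\begin{equation}\label{eq}
u_t=\sum_{i=1}^N\left(|u_{x_i}|^{p_i-2}\,u_{x_i}\right)_{x_i},\qquad\mbox{ in }I\times\Omega.
\end{equation}
The natural benchmark is the equation $u_t=\Delta_pu$, for which $\nabla u$ is locally bounded and H\"older continuous by the work of DiBenedetto and Friedman \cite{DF}, see also \cite[Chapters VIII and IX]{Dib}. That theory uses the fact that ellipticity is lost only where the whole gradient vanishes. Equation \eqref{eq} becomes degenerate or singular as soon as one partial derivative vanishes.

For $p_1=\dots=p_N=p>2$, Bousquet, Brasco, Leone and Verde \cite{BBLV} proved that $\nabla u\in L^\infty_{\rm loc}$. Ambrosio \cite{Am} extended this to a widely degenerate equation, again with a single exponent. These results stop short of the continuity of $\nabla u$. For different exponents, the local gradient bound is stated as an open problem in \cite[Remark 1.3]{BBLV}. Lipschitz solutions of the Cauchy--Dirichlet problem were constructed in \cite{TT} for regular data, and a Harnack inequality holds in a restricted range of exponents \cite{CMV}. For general $\p$, even the continuity of bounded local solutions is recorded as unknown in the recent paper \cite{CGS}.

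\vskip.2cm\noindent
The stationary theory is more advanced. Lipschitz regularity is proved in \cite{BBLV0} for equal exponents $p\ge2$. For bounded solutions, it is proved in \cite{BB2} when all $p_i\ge2$ and in \cite{BBL} when all $p_i\le2$; see also the earlier work \cite{Lie}. In the plane, Lipschitz solutions are $C^1$ by \cite{BB1,Bo}, and H\"older estimates for the gradient with equal exponents are in \cite{Ka,MX}. Very recently, Lee, Ok and Stroffolini \cite{LOS} and Guan, Liang, Wang and Zhou \cite{GLWZ} proved that Lipschitz stationary solutions are $C^{1,\alpha}$ in higher dimensions, provided that all $p_i\ge2$.

\vskip.2cm\noindent
This paper has two purposes. The first is to prove the gradient bound for \eqref{eq} in the whole range $1<p_i<\infty$. The second is to pass from boundedness to H\"older continuity of $\nabla u$, in a range which contains those of \cite{BBLV}, \cite{LOS} and \cite{GLWZ}.

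\subsection{Main result}
For $\tau>0$ and $\mathbf R=(R_1,\dots,R_N)\in(0,\infty)^N$, we set
\[
\mathcal Q_{\tau,\mathbf R}(t_0,x_0)=(t_0-\tau,t_0)\times\prod_{i=1}^N(x_{0,i}-R_i,\,x_{0,i}+R_i).
\]

\begin{main}
Let $N\ge2$, $\p\in(1,\infty)^N$, and let $u$ be a locally bounded local weak solution of \eqref{eq}. Given $\mathcal Q=\mathcal Q_{\tau,\mathbf R}(t_0,x_0)\Subset I\times\Omega$ and a positive number $\omega\ge\operatorname{ess\,osc}_{\mathcal Q}u$, set
\[
\mathcal Q'=\mathcal Q_{\frac\tau2,\frac{\mathbf R}2}(t_0,x_0)\qquad\mbox{ and }\qquad
\Lambda=\frac{\omega^2}{\tau}+\sum_{i=1}^N\left(\frac{\omega}{R_i}\right)^{p_i}.
\]
\begin{enumerate}
\item[(i)] We have $\nabla u\in L^\infty_{\rm loc}(I\times\Omega)$ and, for some $C=C(N,\p)$,
\begin{equation}\label{mainlip}
\sum_{i=1}^N\|u_{x_i}\|_{L^\infty(\mathcal Q')}^{p_i}\le C\,\Lambda.
\end{equation}
\item[(ii)] Assume in addition that
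\begin{equation}\label{H}
\mbox{at most one of the exponents $p_i$ is smaller than $2$,}\qquad\mbox{ or }\qquad N=2.
\end{equation}
Then $\nabla u$ is locally H\"older continuous. There are $\alpha\in(0,1)$ and $C$, depending only on $N$ and $\p$, such that for all $(t,x),(s,y)\in\mathcal Q'$
\begin{equation}\label{mainhol}
\sum_{i=1}^N\frac{|u_{x_i}(t,x)-u_{x_i}(s,y)|}{\Lambda^{1/p_i}}\le C\left(\frac{\Lambda^{1/2}\,|t-s|^{1/2}}{\omega}+\sum_{j=1}^N\frac{\Lambda^{1/p_j}\,|x_j-y_j|}{\omega}\right)^{\alpha}.
\end{equation}
More generally, this holds for every $\p$ in an open set $\mathcal P_N\subset(1,\infty)^N$ which contains all the vectors satisfying \eqref{H}.
\end{enumerate}
\end{main}

When $p_1=\dots=p_N=p>2$, local weak solutions in $L^p_{\rm loc}(I;W^{1,p}_{\rm loc}(\Omega))$ are continuous in time with values in $L^2_{\rm loc}$ (see \cite[Section 5]{BBLV}) and locally bounded (see \cite[Chapter V]{Dib}). Thus the conclusion of \cite{BBLV} improves, with no further assumption.

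\begin{coro}
Let $p_1=\dots=p_N=p>2$. The spatial gradient of every local weak solution $u\in L^p_{\rm loc}(I;W^{1,p}_{\rm loc}(\Omega))$ of \eqref{eq} is locally H\"older continuous in $I\times\Omega$, with an exponent depending only on $N$ and $p$.
\end{coro}

\begin{rem}[Scalings]\label{rem:scaling}
For all $a,b>0$, the transformation
\[
u\ \mapsto\ \frac1a\,u\left(\frac{a^2}{b}\,t,\ \frac{a}{b^{1/p_1}}\,x_1,\dots,\frac{a}{b^{1/p_N}}\,x_N\right)
\]
maps solutions of \eqref{eq} to solutions. Both \eqref{mainlip} and \eqref{mainhol} are invariant under it.
\end{rem}

\begin{rem}[Optimality]
Local boundedness cannot be dropped: for $\p=(2,\dots,2,4)$ and $N\ge6$ there are unbounded stationary solutions, found by Giaquinta \cite{Gia} and Marcellini. Moreover, with $p_i'=p_i/(p_i-1)$ and $i\ne j$, the function $|x_i|^{p_i'}/p_i'-|x_j|^{p_j'}/p_j'$ is a solution (see \cite{BB1,LOS}). Hence $\alpha\le1/(p_i-1)$ for every $i$, and $\nabla u$ need not be Lipschitz. Our value of $\alpha$ comes from a compactness argument and is not explicit.
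\end{rem}

\begin{rem}[Several singular exponents]
Since $\mathcal P_N$ is open, part (ii) also covers $p_1=\dots=p_N=p>2-\varepsilon_N$, for some $\varepsilon_N>0$. For $N\ge3$, the cases of (ii) with an exponent below $2$ seem to be new even for stationary solutions. We have not been able to decide whether $\mathcal P_N$ can be taken to be the whole of $(1,\infty)^N$ when $N\ge3$. The restriction on the number of singular exponents is used only in Steps 2 and 3 of the proof of Proposition \ref{prop:decay}.
\end{rem}

\subsection{Technical aspects of the proof}
We prove a priori estimates for smooth solutions of a regularized equation $v_t=\sum_i(A_i(v_{x_i}))_{x_i}$. On a set where $v_{x_k}$ stays away from $0$, the energy estimate for $v_{x_k}$ controls $v_{x_kx_k}$, but not $v_{x_kx_j}$ for $j\ne k$. In \cite{BBLV0,BBLV,GLWZ,LOS}, the missing derivatives are recovered by differentiating the equation in further directions. This uses an upper bound on each $A_i'$, which fails when $p_i<2$.

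We do not recover these derivatives. We observe instead that $v_{x_kx_j}$ is the $x_k$-derivative of the bounded function $v_{x_j}$. Together with the control on $v_{x_kx_k}$, this gives \emph{half a derivative} in every direction for the truncations of $v_{x_k}$, which is enough for De Giorgi's iteration. The upper bound on $A_i'$ can then be avoided by an integration by parts, a familiar device in subquadratic problems. Part (i) follows by scaling.

For part (ii), we argue by contradiction and arrive at a solution defined for all negative times, whose gradient ranges in a compact set $\mathcal G$. We select a point $\overline\xi$ at which $\mathcal G$ has a corner in all the degenerate directions. This geometric idea is the key to the elliptic results of \cite{LOS,GLWZ} (see also \cite{CF}), and we use a weighted form of the convex function of \cite[(1.5)--(1.6)]{GLWZ}. Our direction-dependent scaling also has counterparts in these two papers. Near $\overline\xi$, the half-derivative estimate does not depend on the height of the truncation. It follows that the characteristic function of $\{\nabla v=\overline\xi\}$ belongs to $H^{1/2}_{\rm loc}$ for almost every time, and so it is constant in space. The solution is then affine at arbitrarily early times, and it remains so by uniqueness. In the plane with two singular exponents we use a different argument, which shows that the limit solution is stationary.

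\subsection{Plan of the paper}
Section \ref{sec:2} fixes the notation and collects some tools. The regularized equation and its energy estimates are in Section \ref{sec:3}. Sections \ref{sec:4} and \ref{sec:5} contain the uniform Lipschitz and H\"older estimates. In Section \ref{sec:6} we remove the regularization.

\section{Preliminaries}\label{sec:2}

\subsection{Local solutions}
A \emph{local weak solution} of \eqref{eq} is a function $u\in L^1_{\rm loc}(I\times\Omega)$ with $u_{x_i}\in L^{p_i}_{\rm loc}(I\times\Omega)$ for all $i$, which satisfies \eqref{eq} in the sense of distributions. We write
\[
K_r=(-r,r)^N,\qquad Q_r=(-r^2,0]\times K_r,\qquad \partial_ef=\langle\nabla f,e\rangle.
\]
For $r<R$, a \emph{cut-off function for $(Q_r,Q_R)$} is a smooth $\eta$ with $0\le\eta\le1$, equal to $1$ on $Q_r$, vanishing near the bottom and the lateral boundary of $Q_R$, and such that $|\eta_t|+|\nabla\eta|^2+|D^2\eta|\le C_N\,(R-r)^{-2}$.

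\subsection{Half derivatives}
For an open set $D\subset\R^N$, let
\[
[f]_D^2=\int_D\int_D\frac{|f(x)-f(y)|^2}{|x-y|^{N+1}}\,dx\,dy.
\]
For $f\in C_0^\infty(\R^N)$ we have, by \cite[Proposition 3.4 and Theorem 6.5]{DPV},
\begin{equation}\label{sobolev}
[f]^2_{\R^N}=c_N\int_{\R^N}|\xi|\,|\widehat f(\xi)|^2\,d\xi\qquad\mbox{ and }\qquad\|f\|^2_{L^{\frac{2N}{N-1}}(\R^N)}\le C_N\,[f]^2_{\R^N}.
\end{equation}
By \cite{Br}, a measurable function on a connected open set $D$ with $\int_D\int_D|f(x)-f(y)|\,|x-y|^{-N-1}\,dx\,dy<\infty$ is a.e.\ constant. In particular, for a measurable set $E$,
\begin{equation}\label{brezis}
[1_E]_{K_r}<\infty\qquad\Longrightarrow\qquad|K_r\cap E|=0\quad\mbox{ or }\quad|K_r\setminus E|=0.
\end{equation}

\begin{lm}\label{lm:fourier}
Let $e\in\R^N$ and let $f,g_j,h_j\in C^\infty_0(\R^N)$ satisfy $f_{x_j}=\partial_eg_j+h_j$ for $j=1,\dots,N$. Then
\[
[f]^2_{\R^N}\le C_N\int_{\R^N}\Big(f^2+|\partial_ef|^2+\sum_{j=1}^N(g_j^2+h_j^2)\Big)\,dx.
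\]
\end{lm}
\begin{proof}
We take Fourier transforms in the identity and multiply by $|\widehat f|$. This gives
\[
|\xi_j|\,|\widehat f|^2\le|\langle\xi,e\rangle|\,|\widehat f|\,|\widehat{g_j}|+|\widehat f|\,|\widehat{h_j}|=|\widehat{\partial_ef}|\,|\widehat{g_j}|+|\widehat f|\,|\widehat{h_j}|.
\]
It remains to sum over $j$ and to use \eqref{sobolev} and Plancherel's identity.
\end{proof}

\subsection{Equations with bounded flux}
Let $y$ be a continuous function on a cylinder, with $y_t=\operatorname{div}b$ in the sense of distributions and $|\nabla y|+|b|\le M$. Its mollification $y^h$ in the spatial variable, at scale $h$, satisfies $|y^h-y|\le M\,h$ and $|y^h_t|\le C_N\,M/h$. The choice $h=|t-s|^{1/2}$ gives
\begin{equation}\label{timeholder}
|y(t,x)-y(s,x)|\le C_N\,M\,|t-s|^{\frac12},
\end{equation}
whenever $x$ is at distance more than $|t-s|^{1/2}$ from the lateral boundary. Applying the chain rule to the Lipschitz function $y^h$ and letting $h\to0$, we also get
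\begin{equation}\label{chain}
\left[\int\Phi(y)\,\psi\,dx\right]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\Phi''(y)\,\langle b,\nabla y\rangle\,\psi\,dx\,dt=\int_{t_1}^{t_2}\!\!\int\Big(\Phi(y)\,\psi_t-\Phi'(y)\,\langle b,\nabla\psi\rangle\Big)\,dx\,dt,
\end{equation}
for $\Phi\in C^2(\R)$ and $\psi$ smooth and compactly supported in $x$. By approximation, we may take $\Phi(s)=(s-\kappa)_+^2$.

\section{Energy estimates for a regularized equation}\label{sec:3}

Throughout Sections \ref{sec:3}--\ref{sec:5}, we fix $\gamma\in(0,1)$ and only consider exponents such that
\begin{equation}\label{gamma}
1+\gamma<p_i<1+\frac1\gamma,\qquad i=1,\dots,N.
\end{equation}

\subsection{An approximating equation}
For $0<\varepsilon<1$, let
\[
m_i(s)=\left(\frac{\varepsilon^2+s^2}{1+\varepsilon^2s^2}\right)^{\frac{p_i-2}{2}}\qquad\mbox{ and }\qquad A_i^\varepsilon(s)=s\,m_i(s).
\]
The regularized equation is
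\begin{equation}\label{reg}
u_t=\sum_{i=1}^N\big(A_i^\varepsilon(u_{x_i})\big)_{x_i}.
\end{equation}
We have $m_i(1)=1$ and
\begin{equation}\label{logm}
\frac{s\,m_i'(s)}{m_i(s)}=(p_i-2)\,\theta(s),\qquad\mbox{ where }\ \theta(s)=\frac{s^2}{\varepsilon^2+s^2}-\frac{\varepsilon^2s^2}{1+\varepsilon^2s^2}\in[0,1].
\end{equation}
Hence $\gamma\,m_i\le(A^\varepsilon_i)'\le m_i/\gamma$. In particular, \eqref{reg} is uniformly parabolic for each fixed $\varepsilon$. None of the constants below depends on $\varepsilon$.

For $c\in\R$ and $\mu\ge0$, we set
\[
\varphi_i(c,\mu)=\mu\,\sqrt{m_i(|c|+\mu)}.
\]
By \eqref{logm}, the derivative of $\log\varphi_i$ with respect to $\log\mu$ lies between $1$ and $p_i/2$, and so in $[1/2,1/\gamma]$. Thus $\varphi_i(c,\cdot)$ is an increasing bijection of $[0,\infty)$. Its inverse $\mu_i(c,\cdot)$ satisfies $\mu_i(0,1)=1$ and
\begin{equation}\label{mu}
\left(\frac{\lambda'}{\lambda}\right)^\gamma\le\frac{\mu_i(c,\lambda')}{\mu_i(c,\lambda)}\le\left(\frac{\lambda'}{\lambda}\right)^2,\qquad\mbox{ for }0<\lambda\le\lambda'.
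\end{equation}

\subsection{Normalized solutions}
We now describe the equations obtained by rescaling \eqref{reg} around an affine function. Let $\Gamma=2^{1/\gamma}/\gamma$.

\begin{defi}
A \emph{normalized solution} in $Q_R$, with exponents $\p$, is a function $v\in C^\infty(Q_R)$ such that
\[
\max_i|v_{x_i}|\le1\qquad\mbox{ and }\qquad v_t=\sum_{i=1}^N\big(A_i(v_{x_i})\big)_{x_i},\qquad\mbox{ in }Q_R,
\]
where $A_i\in C^\infty([-1,1])$, $A_i(0)=0$ and, for some $s_i^*\in[-1,1]$,
\begin{equation}\label{class}
\frac1\Gamma\,|s-s_i^*|^{(p_i-2)_+}\le A_i'(s)\le\Gamma\,|s-s_i^*|^{-(2-p_i)_+},\qquad\mbox{ for }s\in[-1,1]\setminus\{s_i^*\}.
\end{equation}
\end{defi}

Integrating \eqref{class} and using \eqref{gamma}, we find $C=C(\gamma)$ such that
\begin{equation}\label{modA}
\frac1C\,|s-s'|^{\frac1\gamma}\le|A_i(s)-A_i(s')|\le C\,|s-s'|^\gamma,\qquad\mbox{ for }s,s'\in[-1,1].
\end{equation}
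In particular $|A_i|\le C$. If $v$ is a normalized solution in $Q_R$, then so is $-v$, with $-A_i(-s)$ in place of $A_i(s)$. Moreover,
\[
v^r(t,x):=\frac1r\,v(r^2t,r\,x)
\]
is a normalized solution in $Q_{R/r}$, with the same functions $A_i$.

\begin{lm}\label{lm:scaling}
Let $c\in\R^N$, $\lambda,\rho>0$, and set $\mu_i=\mu_i(c_i,\lambda)$ and $r_i=\lambda\rho/\mu_i$. Let $u$ be a smooth solution of \eqref{reg} in
\[
\mathcal C(t_0,x_0;c,\lambda,\rho):=(t_0-\rho^2,t_0]\times\prod_{i=1}^N(x_{0,i}-r_i,\,x_{0,i}+r_i),
\]
with $|u_{x_i}-c_i|\le\mu_i$ there, for every $i$. Then
\[
v(s,y)=\frac{u(t,x)-\langle c,x\rangle}{\lambda\,\rho},\qquad\mbox{ where }\ t=t_0+\rho^2s,\quad x_i=x_{0,i}+r_i\,y_i,
\]
is a normalized solution in $Q_1$, and $v_{y_i}=(u_{x_i}-c_i)/\mu_i$.
\end{lm}
\begin{proof}
Since $\lambda^2=\mu_i^2\,m_i(|c_i|+\mu_i)$, the chain rule gives the equation for $v$, with
\[
A_i(s)=\frac{A_i^\varepsilon(c_i+\mu_is)-A^\varepsilon_i(c_i)}{\mu_i\,m_i(|c_i|+\mu_i)}.
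\]
To check \eqref{class}, we omit the index $i$. Let $s^*$ be the point of $[-1,1]$ closest to $-c/\mu$, and let $d=|c+\mu s|/(|c|+\mu)$. For $|s|\le1$ we have $|s-s^*|/2\le d\le1$. This is clear if $|c|\le\mu$. If $c>\mu$, then $s^*=-1$ and the lower bound reduces to $(c-\mu)(1-s)\ge0$; the case $c<-\mu$ is symmetric. By \eqref{logm}, the ratio $m(c+\mu s)/m(|c|+\mu)$ lies between $1$ and $d^{p-2}$. Therefore
\[
\gamma\,d^{(p-2)_+}\le A'(s)\le\gamma^{-1}\,d^{-(2-p)_+},
\]
and \eqref{class} follows because $|p-2|\le1/\gamma$.
\end{proof}

\subsection{Caccioppoli-type inequalities}
The next definition lists what we need from a directional derivative. It will be used both with $\delta$ fixed, and with $\delta\to0$ and $L$ fixed.

\begin{defi}
Let $v$ be a normalized solution in $Q_1$. Let $e$ be a unit vector, $\ell\in\R$, $\delta>0$ and $L\ge1$. The function
\[
z=\frac{\partial_ev-\ell}{\delta}
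\]
is \emph{$L$-admissible} if there exist a set $S\subset\{1,\dots,N\}$, outside which the components of $e$ vanish, numbers $c_j$ for $j\notin S$, and functions $B_1,\dots,B_N\in C^1([-1,1])$, such that:
\begin{enumerate}
\item[(A1)] $z\le L$ in $Q_1$;
\item[(A2)] on $\{0<z<1\}$, we have $A_i'(v_{x_i})\ge1/L$ for $i\in S$, and $|v_{x_j}-c_j|\le L\,\delta$ for $j\notin S$;
\item[(A3)] on $\{z>0\}$, we have for every $i$
\[
|A_i(v_{x_i})-B_i(v_{x_i})|\le L\,\delta\qquad\mbox{ and }\qquad B_i'(v_{x_i})^2\le L\,A_i'(v_{x_i})\,1_{\{z<1\}}.
\]
\end{enumerate}
\end{defi}

\begin{lm}[Caccioppoli inequality]\label{lm:cacc}
Let $z$ be $L$-admissible, $0\le\kappa<1$ and $0<r<R\le1$. Then, with $C=C(N,L)$,
\[
\sup_{-r^2<\tau\le0}\int_{K_r}\big(\min\{z(\tau,x),1\}-\kappa\big)_+^2\,dx+\sum_{i\in S}\iint_{Q_r\cap\{\kappa<z<1\}}z_{x_i}^2\,dt\,dx\le C\,\frac{|Q_R\cap\{z>\kappa\}|}{(R-r)^2}.
\]
\end{lm}
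\begin{proof}
Differentiating the equation in the direction $e$, we get $z_t=\sum_i(A_i'(v_{x_i})\,z_{x_i})_{x_i}$. Define $H$ by $H(\kappa)=0$ and $H'(s)=(\min\{s,1\}-\kappa)_+$. By (A1),
\[
0\le H'(z)\le1_{\{z>\kappa\}}\qquad\mbox{ and }\qquad\tfrac12\,H'(z)^2\le H(z)\le L\,1_{\{z>\kappa\}}.
\]
Let $\eta$ be a cut-off function for $(Q_r,Q_R)$, and set
\[
E=\{\kappa<z<1\},\qquad Y=\frac{|Q_R\cap\{z>\kappa\}|}{(R-r)^2},\qquad\mathcal D=\sum_{i=1}^N\iint1_E\,A_i'(v_{x_i})\,z_{x_i}^2\,\eta^2.
\]
Here and below, double integrals are over $(-R^2,\tau)\times K_R$. Testing with $H'(z)\,\eta^2$ gives
\begin{equation}\label{cacc1}
\int_{\{\tau\}\times K_R}H(z)\,\eta^2\,dx+\mathcal D=\iint H(z)\,(\eta^2)_t-\sum_{i=1}^N\iint H'(z)\,A_i'(v_{x_i})\,z_{x_i}\,(\eta^2)_{x_i}.
\end{equation}
The first term on the right-hand side is at most $C\,Y$. In the second, we set $D_i=A_i-B_i$ and use $z_{x_i}=\partial_ev_{x_i}/\delta$ to write
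\[
A_i'(v_{x_i})\,z_{x_i}=B_i'(v_{x_i})\,z_{x_i}+\frac1\delta\,\partial_e\big(D_i(v_{x_i})\big).
\]
By (A3) and Young's inequality, the terms containing $B_i'$ contribute at most
\[
2\sum_{i=1}^N\iint1_E\,\sqrt{L\,A_i'(v_{x_i})}\;|z_{x_i}|\,\eta\,|\nabla\eta|\le\frac14\,\mathcal D+C\,Y.
\]
In the terms containing $D_i$, we integrate by parts in the direction $e$. They become
\[
\sum_{i=1}^N\iint\frac{D_i(v_{x_i})}{\delta}\,\Big(1_E\,\partial_ez\,(\eta^2)_{x_i}+H'(z)\,\partial_e(\eta^2)_{x_i}\Big).
\]
On $\{z>0\}$ we have $|D_i(v_{x_i})|\le L\,\delta$. On $E$, (A2) gives
\begin{equation}\label{ez}
|\partial_ez|^2\le\sum_{i\in S}z_{x_i}^2\le L\sum_{i=1}^NA_i'(v_{x_i})\,z_{x_i}^2.
\end{equation}
Thus these terms are also bounded by $\mathcal D/4+C\,Y$. We absorb $\mathcal D/2$ in \eqref{cacc1} and conclude by using \eqref{ez} once more.
\end{proof}

\begin{lm}[Gain of half a derivative]\label{lm:half}
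Let $z$ be $L$-admissible, $0\le\kappa<\kappa'\le1$ and $0<r<R\le1$. Let $\Psi:\R\to[0,1]$ be smooth, with $\Psi=0$ on $(-\infty,\kappa]$, $\Psi=1$ on $[\kappa',\infty)$ and $|\Psi'|^2+|\Psi''|\le100\,(\kappa'-\kappa)^{-2}$. Let $\zeta\in C_0^\infty(K_{(r+R)/2})$ satisfy $0\le\zeta\le1$, $\zeta=1$ on $K_r$ and $|\nabla\zeta|\le C_N/(R-r)$. Then, with $C=C(N,L)$,
\[
\int_{-r^2}^0\big[\Psi(z(t,\cdot))\,\zeta\big]^2_{\R^N}\,dt\le C\,\frac{|Q_R\cap\{z>\kappa\}|}{(\kappa'-\kappa)^4\,(R-r)^2}.
\]
\end{lm}
\begin{proof}
At each fixed time, we apply Lemma \ref{lm:fourier} to $f=\Psi(z)\,\zeta$. For $j\in S$, we take $g_j=0$ and $h_j=f_{x_j}$. For $j\notin S$, let $y_j=(v_{x_j}-c_j)/\delta$. Since $z_{x_j}=\partial_ey_j$, we have $f_{x_j}=\partial_eg_j+h_j$ with
\[
g_j=y_j\,\Psi'(z)\,\zeta,\qquad h_j=\Psi(z)\,\zeta_{x_j}-y_j\,\Psi''(z)\,\zeta\,\partial_ez-y_j\,\Psi'(z)\,\partial_e\zeta.
\]
The functions $\Psi'(z)$ and $\Psi''(z)$ vanish outside $\{\kappa<z<1\}$, and on this set $|y_j|\le L$ by (A2). Recalling the first inequality in \eqref{ez}, we get
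\[
f^2+|\partial_ef|^2+\sum_{j=1}^N(g_j^2+h_j^2)\le\frac{C}{(\kappa'-\kappa)^4}\left(1_{\{\kappa<z<1\}}\sum_{i\in S}z_{x_i}^2+\frac{1_{\{z>\kappa\}}}{(R-r)^2}\right)1_{K_{(r+R)/2}}.
\]
We integrate and apply Lemma \ref{lm:cacc} with the radii $(r+R)/2$ and $R$.
\end{proof}

\section{Uniform Lipschitz estimate for the regularized equation}\label{sec:4}

The goal of this section is the following bound, valid for all exponents.

\begin{prop}\label{prop:lip}
There exists $M=M(N,\gamma)\ge1$ with the following property. If $u$ is a smooth solution of \eqref{reg} in a neighborhood of $\overline{Q_1}$ and $\osc_{Q_1}u\le1$, then $|u_{x_i}|\le M$ in $Q_{1/2}$, for every $i$.
\end{prop}

We first turn the energy estimates into pointwise information.

\begin{lm}[De Giorgi-type lemma]\label{lm:DG}
There exists $\nu=\nu(N,L)>0$ such that, for every $L$-admissible $z$,
\[
|Q_1\cap\{z>0\}|\le\nu\qquad\Longrightarrow\qquad z\le\frac12\ \mbox{ in }Q_{1/2}.
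\]
\end{lm}
\begin{proof}
For $n\ge0$, let $r_n=\frac12+2^{-n-1}$, $\kappa_n=\frac12-2^{-n-1}$ and
\[
Y_n=|Q_{r_n}\cap\{z>\kappa_n\}|,\qquad E_n(t)=\{x\in K_{r_{n+1}}:\ z(t,x)>\kappa_{n+1}\}.
\]
We use Lemmas \ref{lm:cacc} and \ref{lm:half} with levels $\kappa_n<\kappa_{n+1}$ and radii $r_{n+1}<r_n$. Since $\Psi(z)\,\zeta=1$ on $E_n(t)$, the two lemmas and \eqref{sobolev} give
\[
\sup_{-r_{n+1}^2<t\le0}|E_n(t)|\le C\,16^n\,Y_n\qquad\mbox{ and }\qquad\int_{-r_{n+1}^2}^0|E_n(t)|^{\frac{N-1}N}\,dt\le C\,64^n\,Y_n.
\]
Consequently,
\[
Y_{n+1}=\int_{-r_{n+1}^2}^0|E_n(t)|\,dt\le C_1\,b^n\,Y_n^{1+\frac1N},\qquad\mbox{ with }b=256,\quad C_1=C_1(N,L).
\]
If $Y_0\le\nu:=C_1^{-N}\,b^{-N^2}$, induction gives $Y_n\le\nu\,b^{-Nn}$. Thus $|Q_{1/2}\cap\{z>1/2\}|=0$, and we conclude by continuity.
\end{proof}

\begin{lm}\label{lm:flat}
For every $\beta\in(0,1)$ there exists $\vartheta=\vartheta(N,\gamma,\beta)>0$ such that, if $v$ is a normalized solution in $Q_r$ and $\xi\in[-1,1]^N$, then
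\[
\fint_{Q_r}|\nabla v-\xi|\,dt\,dx\le\vartheta\qquad\Longrightarrow\qquad\max_k|v_{x_k}-\xi_k|\le\beta\ \mbox{ in }Q_{r/2}.
\]
\end{lm}
\begin{proof}
We may assume that $r=1$. Fix $k$ and set $\delta=\beta/4$. For at least one of the two values $\ell=\xi_k+\delta$ and $\ell=\xi_k+3\,\delta$, the interval $(\ell,\ell+\delta)$ has distance at least $\delta/2$ from $s_k^*$. With this $\ell$, let $z=(v_{x_k}-\ell)/\delta$. We take $S=\{k\}$, $c_j=0$ and $B_i=0$. By \eqref{class}, \eqref{modA} and $|v_{x_j}|\le1$, the function $z$ is $L$-admissible for some $L=L(\gamma,\beta)$. Chebyshev's inequality gives $|Q_1\cap\{z>0\}|\le|Q_1|\,\vartheta/\delta$. If $\vartheta$ is small enough, Lemma \ref{lm:DG} yields $v_{x_k}\le\ell+\delta/2\le\xi_k+\beta$ in $Q_{1/2}$. The lower bound follows by considering $-v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lip}]
There are two steps.
\vskip.2cm\noindent
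{\bf Step 1: normalized solutions with small oscillation}. We claim that there exists $T=T(N,\gamma)\ge1$ such that, for every normalized solution $v$ in $Q_1$,
\begin{equation}\label{smallosc}
\osc_{Q_1}v\le\frac1T\qquad\Longrightarrow\qquad\max_k|v_{x_k}(0,0)|<2^{-\frac2\gamma}.
\end{equation}
We can suppose that $|v|\le1/T$. We test the equation with $v\,\eta$, where $\eta$ is a cut-off function for $(Q_{1/2},Q_1)$. By \eqref{modA},
\[
\frac1C\sum_{i=1}^N\iint_{Q_{1/2}}|v_{x_i}|^{1+\frac1\gamma}\le\sum_{i=1}^N\iint_{Q_1}A_i(v_{x_i})\,v_{x_i}\,\eta\le\iint_{Q_1}\Big(\frac{v^2}2\,\eta_t-v\sum_{i=1}^NA_i(v_{x_i})\,\eta_{x_i}\Big)\le\frac CT.
\]
For $T$ large, the claim follows from Lemma \ref{lm:flat} with $r=1/2$ and $\xi=0$.
\vskip.2cm\noindent
{\bf Step 2: choice of a point and of a scale}. On $\overline{Q_1}$, consider the continuous functions
\[
\mathcal U=\max_i\varphi_i(0,|u_{x_i}|)\qquad\mbox{ and }\qquad d(t,x)=\min\{1+t,\,1-|x_1|,\dots,1-|x_N|\}.
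\]
Observe that $\mathcal U\le\lambda$ if and only if $|u_{x_i}|\le\mu_i(0,\lambda)$ for all $i$. We show that $d\,\mathcal U^\gamma\le T$.

Suppose not, and let $(t_0,x_0)$ be a maximum point of $d\,\mathcal U^\gamma$. Set
\[
d_0=d(t_0,x_0)\in(0,1],\qquad\lambda=2^{\frac1\gamma}\,\mathcal U(t_0,x_0),\qquad\rho=\frac T\lambda.
\]
Then $\lambda^\gamma\ge2\,T/d_0\ge1$, and $\mathcal U\le\lambda$ on $\{d\ge d_0/2\}$ by maximality. By \eqref{mu},
\[
\frac{\lambda\,\rho}{\mu_i(0,\lambda)}\le\frac T{\lambda^\gamma}\le\frac{d_0}2\qquad\mbox{ and }\qquad\rho^2\le\left(\frac T{\lambda^\gamma}\right)^2\le\frac{d_0}2.
\]
Hence $\mathcal C(t_0,x_0;0,\lambda,\rho)\subset\{d\ge d_0/2\}$. Lemma \ref{lm:scaling} produces a normalized solution $v$ with $\osc_{Q_1}v\le1/(\lambda\rho)=1/T$. If the index $k$ realizes the maximum defining $\mathcal U(t_0,x_0)$, then by \eqref{mu}
\[
|v_{y_k}(0,0)|=\frac{\mu_k(0,2^{-1/\gamma}\lambda)}{\mu_k(0,\lambda)}\ge2^{-\frac2\gamma}.
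\]
This contradicts \eqref{smallosc}. Since $d\ge1/2$ in $Q_{1/2}$, we obtain $\mathcal U\le(2\,T)^{1/\gamma}$ there. By \eqref{mu}, we can take $M=(2\,T)^{2/\gamma}$.
\end{proof}

\section{Uniform H\"older estimate for the gradient}\label{sec:5}

\subsection{Limits of normalized solutions}
We write $Q_\infty=(-\infty,0]\times\R^N$.

\begin{lm}\label{lm:limit}
For $n\ge1$, let $v_n$ be a normalized solution in $Q_n$ with $v_n(0,0)=0$. Its exponents, its functions $A_{i,n}$ and its points $s^*_{i,n}$ may depend on $n$. Along a subsequence, $s^*_{i,n}\to s_i^*$, $A_{i,n}\to A_i$ uniformly, $v_n\to v$ locally uniformly in $Q_\infty$, and $\nabla v_n\to\nabla v$ almost everywhere. Moreover:
\begin{enumerate}
\item[(a)] the functions $A_i$ are increasing and satisfy \eqref{modA}, we have $v_t=\sum_i(A_i(v_{x_i}))_{x_i}$ in the sense of distributions, and $|v(t,x)-v(s,x)|\le C\,|t-s|^{1/2}$;
\item[(b)] if $v(t_0,\cdot)$ is affine for some $t_0<0$, then $v(t,\cdot)=v(t_0,\cdot)$ for all $t\in[t_0,0]$.
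\end{enumerate}
\end{lm}
\begin{proof}
The uniform convergences follow from \eqref{modA}, \eqref{timeholder} and the Ascoli--Arzel\`a theorem. Let $\eta$ be a cut-off function for $(Q_R,Q_{2R})$. We test the difference of the equations of $v_n$ and $v_k$ with $(v_n-v_k)\,\eta$. This gives
\[
\sum_{i=1}^N\iint\Big(A_{i,n}\big((v_n)_{x_i}\big)-A_{i,k}\big((v_k)_{x_i}\big)\Big)\,(v_n-v_k)_{x_i}\,\eta\,dt\,dx\to0,\qquad\mbox{ as }n,k\to\infty.
\]
Replacing $A_{i,k}$ by $A_{i,n}$ produces an error which tends to $0$. By \eqref{modA}, $\nabla v_n$ is thus a Cauchy sequence in $L^{1+1/\gamma}(Q_R)$, for every $R$. This gives the a.e.\ convergence along a subsequence, and (a) follows.

To prove (b), let $\xi$ be the gradient of $v(t_0,\cdot)$ and set $y=v-v(t_0,\cdot)$. Then $y_t=\operatorname{div}b$, where $b_i=A_i(v_{x_i})-A_i(\xi_i)$ is bounded and $\langle b,\nabla y\rangle\ge0$. Let $\zeta\in C_0^\infty(K_{2R})$ satisfy $0\le\zeta\le1$, $\zeta=1$ on $K_R$ and $|\nabla\zeta|\le C/R$. Set $q=2N$ and $Y(t)=\int y(t,x)^q\,\zeta^q\,dx$. By \eqref{chain} and H\"older's inequality,
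\[
Y'\le\frac CR\int|y|^{q-1}\,\zeta^{q-1}\,dx\le C\,R^{-\frac12}\,Y^{1-\frac1q}.
\]
Since $Y(t_0)=0$, we get $Y(t)^{1/q}\le C\,R^{-1/2}\,(t-t_0)$. We conclude by letting $R\to\infty$.
\end{proof}

\subsection{Reduction of the oscillation}

\begin{prop}\label{prop:decay}
Let $\p$ satisfy \eqref{H} and \eqref{gamma}. There exist an open neighborhood $\mathcal V$ of $\p$, in which \eqref{gamma} holds, and $\sigma\in(0,1)$, such that every normalized solution $v$ in $Q_1$ with exponents in $\mathcal V$ satisfies
\[
\osc_{Q_\sigma}v_{x_i}\le\frac14,\qquad i=1,\dots,N.
\]
\end{prop}
\begin{proof}
Suppose that the statement is false. After a dilation, we find normalized solutions $u_n$ in $Q_n$, with exponents converging to $\p$, such that $\operatorname{diam}\nabla u_n(Q_1)>1/4$.
\vskip.2cm\noindent
{\bf Step 1: the same range of the gradient at all scales}. The non-empty compact subsets of $[-1,1]^N$ form a compact space for the Hausdorff distance $d_H$. Along a subsequence, for every integer $k\ge1$ the sets $\overline{\nabla u_n(Q_k)}$ converge to a compact set $\mathcal G_k$. The sets $\mathcal G_k$ increase, so they converge to $\mathcal G=\overline{\bigcup_k\mathcal G_k}$. We have $\operatorname{diam}\mathcal G\ge1/4$.

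For every $n$, choose an index $n'\ge n^3$ such that $d_H(\overline{\nabla u_{n'}(Q_k)},\mathcal G_k)\le1/n$ for $k=n$ and for $k=n^3$. Define
\[
v_n(t,x)=\frac{u_{n'}(n^4t,n^2x)-u_{n'}(0,0)}{n^2}.
\]
This is a normalized solution in $Q_n$, and its exponents $p_{i,n}$ converge to $p_i$. For $1/n\le r\le n$, we have $\nabla u_{n'}(Q_n)\subset\nabla v_n(Q_r)\subset\nabla u_{n'}(Q_{n^3})$. Therefore
\begin{equation}\label{range}
\lim_{n\to\infty}d_H\Big(\overline{\nabla v_n(Q_r)},\,\mathcal G\Big)=0,\qquad\mbox{ for every }r>0.
\end{equation}
We pass to the subsequence of Lemma \ref{lm:limit} and keep the notation $v$, $A_i$, $s_i^*$ for the limits. By \eqref{range}, $\nabla v\in\mathcal G$ almost everywhere. It is enough to prove that
\begin{equation}\label{goal}
\inf\left\{\fint_{Q_r}|\nabla v-\xi|\,dt\,dx\ :\ r>0,\ \xi\in[-1,1]^N\right\}=0.
\end{equation}
Indeed, given $\beta\in(0,1)$, we then find $r$ and $\xi$ such that Lemma \ref{lm:flat} applies to $v_n$ in $Q_r$ for all large $n$. By \eqref{range}, we get $\operatorname{diam}\mathcal G\le2\sqrt N\,\beta$, a contradiction for small $\beta$.

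In Steps 2--4 we prove \eqref{goal} when at most one exponent is smaller than $2$. Up to relabeling, we assume there that $p_j\ge2$ for $j\ge2$. Step 5 covers the remaining case of \eqref{H}.
\vskip.2cm\noindent
{\bf Step 2: a corner of $\mathcal G$}. We adapt \cite[(1.5)--(1.6)]{GLWZ}. Let $\overline\xi$ be a maximum point on $\mathcal G$ of
\[
F(\xi)=\sum_{i=1}^N\Big(|\xi_i-s_i^*|^2+\beta_i\,|\xi_i-s_i^*|\Big),\qquad\mbox{ where }\beta_1\ge1,\quad\beta_2=\dots=\beta_N=1,
\]
and let $S=\{i:\ \overline\xi_i\ne s_i^*\}$. This set is not empty, because $\mathcal G$ has more than one point. On $\mathcal G\cap\{\xi_1=s_1^*\}$ we have $F\le6N$. Thus, unless $\mathcal G\subset\{\xi_1=s_1^*\}$, we can fix $\beta_1$ so large that $1\in S$. In either case,
\begin{equation}\label{alt}
\mbox{for every }j\notin S,\qquad p_j\ge2\quad\mbox{ or }\quad\mathcal G\subset\{\xi_j=\overline\xi_j\}.
\end{equation}
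Define $a\in\R^N\setminus\{0\}$ by $a_i=2\,(\overline\xi_i-s_i^*)+\beta_i\operatorname{sign}(\overline\xi_i-s_i^*)$ for $i\in S$, and $a_j=0$ for $j\notin S$. We set
\[
e=\frac a{|a|}\qquad\mbox{ and }\qquad w(\xi)=\langle\overline\xi-\xi,e\rangle.
\]
Expanding the squares and using the convexity of the absolute value, we get
\[
F(\xi)-F(\overline\xi)\ge\langle a,\xi-\overline\xi\rangle+|\xi-\overline\xi|^2+\sum_{j\notin S}|\xi_j-\overline\xi_j|.
\]
By the maximality of $\overline\xi$, it follows that
\begin{equation}\label{corner}
|\xi-\overline\xi|^2+\sum_{j\notin S}|\xi_j-\overline\xi_j|\le|a|\,w(\xi),\qquad\mbox{ for every }\xi\in\mathcal G.
\end{equation}
\vskip.1cm\noindent
{\bf Step 3: admissibility, uniformly in $\delta$}. Let $d=\frac14\min_{i\in S}|\overline\xi_i-s_i^*|\le\frac12$, and set
\[
\delta_0=\frac{d^2}{|a|},\qquad L=\max\big\{|a|,\ \Gamma\,d^{-1/\gamma}\big\}.
\]
Fix $r>0$ and $0<\delta<\delta_0$. We claim that, for all large $n$, the function
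\[
z_n=\frac34-\frac{w(\nabla v_n^r)}{\delta}=\frac{\partial_ev_n^r-\big(\langle\overline\xi,e\rangle-\frac34\,\delta\big)}{\delta}
\]
is $L$-admissible. The point is that $L$ depends neither on $r$ nor on $\delta$.

By \eqref{range} and \eqref{corner}, for large $n$ we have
\[
|\nabla v_n^r-\overline\xi|^2+\sum_{j\notin S}|(v_n^r)_{x_j}-\overline\xi_j|\le|a|\left(w(\nabla v_n^r)+\frac\delta8\right),\qquad\mbox{ in }Q_1.
\]
Hence $z_n\le7/8$ in $Q_1$, which gives (A1). Moreover, on $\{z_n>0\}$,
\begin{equation}\label{cap}
|\nabla v_n^r-\overline\xi|\le d\qquad\mbox{ and }\qquad|(v_n^r)_{x_j}-\overline\xi_j|\le L\,\delta\quad\mbox{ for }j\notin S.
\end{equation}
For large $n$, if $i\in S$ and $|s-\overline\xi_i|\le d$, then $|s-s^*_{i,n}|\ge d$. Thus by \eqref{class}
\begin{equation}\label{nondeg}
\frac1L\le A_{i,n}'(s)\le L,\qquad\mbox{ for }i\in S\mbox{ and }s\in[-1,1]\mbox{ with }|s-\overline\xi_i|\le d.
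\end{equation}
This proves (A2), with $c_j=\overline\xi_j$. For (A3), we take
\[
B_{i,n}(s)=A_{i,n}(\overline\xi_i)+\int_{\overline\xi_i}^s\min\{A_{i,n}',L\},\qquad\mbox{ so that }\qquad(A_{i,n}-B_{i,n})(s)=\int_{\overline\xi_i}^s(A_{i,n}'-L)_+.
\]
Since $z_n<1$ and $(B'_{i,n})^2\le L\,A'_{i,n}$, the second condition in (A3) holds. For the first, it suffices to show that $(A_{i,n}-B_{i,n})((v_n^r)_{x_i})\to0$ uniformly on $\{z_n>0\}$. By \eqref{alt}, there are three cases:
\begin{itemize}
\item if $i\in S$, this quantity vanishes by \eqref{cap} and \eqref{nondeg};
\item if $p_i\ge2$, we use \eqref{class} and $L\ge\Gamma$ to get
\[
|A_{i,n}-B_{i,n}|\le\Gamma\int_{-1}^1\big(|s|^{-(2-p_{i,n})_+}-1\big)\,ds\to0;
\]
\item if $\mathcal G\subset\{\xi_i=\overline\xi_i\}$, then $(v_n^r)_{x_i}\to\overline\xi_i$ uniformly in $Q_1$ by \eqref{range}, while $|(A_{i,n}-B_{i,n})(s)|\le C\,|s-\overline\xi_i|^\gamma$ by \eqref{modA}.
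\end{itemize}
\vskip.2cm\noindent
{\bf Step 4: the limit is affine}. Let $E=\{(t,x)\in Q_\infty:\ \nabla v=\overline\xi\}$ and denote its time slices by $E_t$. By \eqref{corner}, $w(\nabla v)=0$ on $E$ and $w(\nabla v)>0$ almost everywhere outside $E$.

Since $\overline\xi\in\mathcal G$, property \eqref{range} on $Q_{r/2}$ shows that $\sup_{Q_{1/2}}z_n>1/2$ for large $n$. By Step 3 and Lemma \ref{lm:DG}, we must have $|Q_1\cap\{z_n>0\}|>\nu=\nu(N,L)$. Letting $n\to\infty$, we get $|Q_1\cap\{w(\nabla v^r)\le\delta\}|\ge\nu$. We now let $\delta\to0$ and scale back:
\begin{equation}\label{density}
|E\cap Q_r|\ge\nu\,r^{N+2},\qquad\mbox{ for every }r>0.
\end{equation}
Next, Lemma \ref{lm:half} with levels $0<1/2$ and radii $1/2<1$ gives, for large $n$,
\[
\int_{-1/4}^0\big[\Psi(z_n(t,\cdot))\big]^2_{K_{1/2}}\,dt\le C(N,L).
\]
As $n\to\infty$ and then $\delta\to0$, the function $\Psi(z_n)$ converges almost everywhere to the characteristic function of $\{\nabla v^r=\overline\xi\}$. By Fatou's lemma and scaling, $[1_{E_t}]_{K_{r/2}}<\infty$ for almost every $t\in(-r^2/4,0)$.

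Since $r$ is arbitrary, \eqref{brezis} shows that for almost every $t<0$, either $E_t$ or $\R^N\setminus E_t$ is negligible. By \eqref{density}, the second alternative occurs on a set of times of infinite measure. Thus there are times $t_k\to-\infty$ at which $v(t_k,\cdot)$ is affine with gradient $\overline\xi$. By Lemma \ref{lm:limit} (b), $\nabla v=\overline\xi$ in $Q_\infty$, and \eqref{goal} holds.
\vskip.2cm\noindent
{\bf Step 5: two singular exponents in the plane}. Let now $N=2$ and $p_1,p_2<2$. For large $n$, we have $A_{i,n}'\ge1/\Gamma$ on $[-1,1]$. We first show that
\begin{equation}\label{second}
\iint_{Q_R}\big(|D^2v|^2+v_t^2\big)\,dt\,dx\le C\,R^2,\qquad\mbox{ for every }R>0.
\end{equation}
For $k=1,2$, the function $z=((v_n^{2R})_{x_k}+2)/4$ takes values in $[1/4,3/4]$. It is $L$-admissible with $S=\{1,2\}$, $B_i=0$ and $L=L(\gamma)$. Lemma \ref{lm:cacc} with $\kappa=0$ gives, after scaling, $\iint_{Q_R}|D^2v_n|^2\le C\,R^2$. Next, let $\eta$ be a cut-off function for $(Q_R,Q_{2R})$ and let $F_{i,n}(s)=\int_0^sA_{i,n}$, so that $0\le F_{i,n}\le C$. Testing the equation with $(v_n)_t\,\eta^2$, we obtain
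\[
\iint(v_n)_t^2\,\eta^2\le\sum_{i=1}^2\iint\Big(F_{i,n}\big((v_n)_{x_i}\big)\,(\eta^2)_t-2\,A_{i,n}\big((v_n)_{x_i}\big)\,(v_n)_t\,\eta\,\eta_{x_i}\Big)\le\frac12\iint(v_n)_t^2\,\eta^2+C\,R^2.
\]
Estimate \eqref{second} follows by weak lower semicontinuity.

We now prove that $v$ does not depend on time. Fix $h>0$ and a sign, and set
\[
y(t,x)=\pm\big(v(t,x)-v(t-h,x)\big),\qquad V(\kappa,R)=|Q_R\cap\{y>\kappa\}|\quad\mbox{ for }\kappa>0.
\]
In this part, constants may depend on $h$. By Lemma \ref{lm:limit} (a), $y$ is bounded. It solves $y_t=\operatorname{div}b$, where $b_i$ is the corresponding difference of $A_i(v_{x_i})$. We have $b_i\,y_{x_i}\ge y_{x_i}^2/\Gamma$ and $|b_i|\le C\,|y_{x_i}|^\gamma$, so that
\[
|\nabla y|^2+|b|^{\frac{1+\gamma}\gamma}\le C\,\langle b,\nabla y\rangle.
\]
Let $R\ge1$ and let $\eta$ be as above. Since $(1+\gamma)/\gamma\ge2$, Young's inequality gives
\[
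(y-\kappa)_+\,|b|\,|\nabla\eta^2|\le\frac CR\,|b|\,\eta\,1_{\{y>\kappa\}}\le\Big(\frac12\,\langle b,\nabla y\rangle\,\eta^2+\frac C{R^{1+\gamma}}\Big)\,1_{\{y>\kappa\}}.
\]
We insert this in \eqref{chain}, with $\Phi(s)=(s-\kappa)_+^2$ and $\psi=\eta^2$. For $f=(y-\kappa)_+\,\eta$, we find
\[
\sup_{t\le0}\int f^2\,dx+\iint|\nabla f|^2\,dt\,dx\le\frac C{R^{1+\gamma}}\,V(\kappa,2R).
\]
Ladyzhenskaya's inequality $\int_{\R^2}f^4\le C\int_{\R^2}f^2\int_{\R^2}|\nabla f|^2$ then yields
\begin{equation}\label{growth}
V(2\kappa,R)\le\frac{C}{\kappa^4\,R^{2+2\gamma}}\,V(\kappa,2R)^2.
\end{equation}
For $q\le2$, consider the property: $V(\kappa,R)=O(R^q)$ as $R\to\infty$, for every $\kappa>0$. It holds for $q=2$, since by \eqref{second}
\[
\iint_{Q_R}y^2\le h^2\iint_{Q_{2R}}v_t^2\le C\,R^2,\qquad\mbox{ when }R^2\ge h.
\]
If it holds for $q$, then by \eqref{growth} it holds for $2q-2-2\gamma\le q-2\gamma$. After finitely many steps, it holds for a negative $q$. Since $V$ is non-decreasing in $R$, we get $V\equiv0$, that is $y\le0$. The sign and $h$ were arbitrary, so $v=v(x)$.

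Now \eqref{second} says that $D^2v\in L^2(\R^2)$. Let $\xi_R$ be the average of $\nabla v$ on $K_R$. By the Poincar\'e and Cauchy--Schwarz inequalities, for $R\ge1$,
\[
\fint_{K_R}|\nabla v-\xi_R|\,dx\le\frac CR\int_{K_R}|D^2v|\,dx\le\frac C{\sqrt R}\,\|D^2v\|_{L^2(\R^2)}+C\,\|D^2v\|_{L^2(\R^2\setminus K_{\sqrt R})}.
\]
The right-hand side tends to $0$ as $R\to\infty$. This proves \eqref{goal} in the last case.
\end{proof}

\subsection{Iteration}
For each vector of exponents satisfying \eqref{H}, choose $\gamma$ as in \eqref{gamma} and a neighborhood $\mathcal V$ as in Proposition \ref{prop:decay}. We define $\mathcal P_N$ as the union of these neighborhoods.

\begin{prop}\label{prop:hol}
Let $\p\in\mathcal P_N$. There exist $\alpha\in(0,1)$ and $C>0$, depending only on $N$ and $\p$, such that every $u$ as in Proposition \ref{prop:lip} satisfies
\[
|\nabla u(t,x)-\nabla u(t_0,x_0)|\le C\,\big(|t-t_0|^{\frac12}+|x-x_0|\big)^\alpha,\qquad\mbox{ for }(t,x),(t_0,x_0)\in Q_{1/4}.
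\]
\end{prop}
\begin{proof}
We take $\gamma$ and $\sigma$ from one of the neighborhoods containing $\p$. We may assume that $t\le t_0$. By Proposition \ref{prop:lip}, $|u_{x_i}|\le M$ in $Q_{1/2}$. Set
\[
c=\nabla u(t_0,x_0),\qquad\lambda_0=\max_i\varphi_i(c_i,2M),\qquad\rho_0=\frac1{4\,(1+\lambda_0)}.
\]
Since $1\le|c_i|+2M\le3M$, it follows from $m_i(1)=1$ and \eqref{logm} that $1/C\le\varphi_i(c_i,2M)\le C$. By \eqref{mu}, we get $2M\le\mu_i(c_i,\lambda_0)\le C$. For $k\ge0$, define
\[
\lambda_k=2^{-k}\,\lambda_0,\qquad\rho_k=\left(\frac\sigma2\right)^k\rho_0,\qquad\mu_{i,k}=\mu_i(c_i,\lambda_k),\qquad\mathcal C_k=\mathcal C(t_0,x_0;c,\lambda_k,\rho_k).
\]
By \eqref{mu}, $\mu_{i,k}/4\le\mu_{i,k+1}\le2^{-\gamma}\mu_{i,k}$. Consequently,
\[
\mathcal C_{k+1}\subset\mathcal C(t_0,x_0;c,\lambda_k,\sigma\rho_k)\subset\mathcal C_k\subset Q_{1/2}.
\]
We claim that $|u_{x_i}-c_i|\le\mu_{i,k}$ in $\mathcal C_k$, for all $i$ and $k$. This is true for $k=0$. If it holds for $k$, Lemma \ref{lm:scaling} gives a normalized solution $v$ in $Q_1$ with $\nabla v(0,0)=0$. By Proposition \ref{prop:decay}, $|v_{y_i}|\le1/4$ in $Q_\sigma$. This means that $|u_{x_i}-c_i|\le\mu_{i,k}/4\le\mu_{i,k+1}$ in $\mathcal C(t_0,x_0;c,\lambda_k,\sigma\rho_k)$, and the claim follows.

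Finally, $\mu_{i,k}\le C\,2^{-\gamma k}$, and $\mathcal C_k$ contains $(t_0,x_0)+Q_{r}$ with $r=(\sigma/4)^k/C$. Together with the bound $|u_{x_i}|\le M$, this gives the estimate with $\alpha=\gamma\log2/\log(4/\sigma)$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:6}

We first transfer the a priori estimates to weak solutions on a fixed cylinder, and then rescale.
\vskip.2cm\noindent
{\bf Part 1: approximation}. Let $u$ be a local weak solution of \eqref{eq} in a neighborhood of $\overline{Q_2}$, with $0\le u\le1$. Choose a smooth domain $D$ with $\overline{K_1}\subset D\subset K_2$. Choose $t_*>0$ so small that $Z=(-4,t_*)\times D$ is compactly contained in that neighborhood. We write $A_i^0(s)=|s|^{p_i-2}s$. For small $h>0$, let $g$ and $b_i$ be the space-time mollifications at scale $h$ of $u$ and $A_i^0(u_{x_i})$. They are smooth on $\overline Z$, with $0\le g\le1$ and $g_t=\operatorname{div}b$.

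The functions $A_i^\varepsilon$ are Lipschitz and strongly increasing. By the theory of monotone operators \cite[Chapter III, Proposition 4.1]{Sh}, equation \eqref{reg} has a weak solution $U=U_{\varepsilon,h}$ in $Z$ such that
\[
U-g\in L^2\big((-4,t_*);W^{1,2}_0(D)\big),\qquad U_t\in L^2\big((-4,t_*);W^{-1,2}(D)\big),\qquad U(-4,\cdot)=g(-4,\cdot).
\]
The weak maximum principle gives $0\le U\le1$. Moreover, $U$ is smooth in $Z$. Indeed, its spatial difference quotients solve linear uniformly parabolic equations, so $\nabla U$ is locally H\"older continuous by the De Giorgi--Nash theorem, and Schauder theory applies (see \cite{LSU}).

Let $a_i=(A_i^\varepsilon)^{-1}(b_i)$. We subtract the equations of $U$ and $g$, and test with $U-g$:
\[
\frac12\int_{\{\tau\}\times D}|U-g|^2\,dx=-\sum_{i=1}^N\iint_{(-4,\tau)\times D}\big(A_i^\varepsilon(U_{x_i})-A_i^\varepsilon(a_i)\big)\,(U_{x_i}-g_{x_i})\,dt\,dx.
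\]
By monotonicity, the $i$-th integrand can be negative only where $U_{x_i}$ lies between $a_i$ and $g_{x_i}$. Hence
\[
\sup_\tau\ \frac12\int_{\{\tau\}\times D}|U-g|^2\,dx\le\mathcal E(\varepsilon,h):=\sum_{i=1}^N\iint_Z\big|A_i^\varepsilon(g_{x_i})-b_i\big|\,\big|g_{x_i}-(A_i^\varepsilon)^{-1}(b_i)\big|\,dt\,dx.
\]
As $\varepsilon\to0$, the functions $A_i^\varepsilon$ and their inverses converge locally uniformly to $A_i^0$ and its inverse. Thus $\mathcal E(\varepsilon,h)\to\mathcal E(0,h)$ for fixed $h$. As $h\to0$, the first factor in $\mathcal E(0,h)$ tends to $0$ in $L^{p_i'}(Z)$, while the second is bounded in $L^{p_i}(Z)$. So $\mathcal E(0,h)\to0$.

We can therefore choose $h_n\to0$ and $\varepsilon_n\to0$ such that $U_{\varepsilon_n,h_n}\to u$ in $L^2(Z)$. Proposition \ref{prop:lip} then gives
\begin{equation}\label{unitlip}
\max_i\|u_{x_i}\|_{L^\infty(Q_{1/2})}\le C(N,\p).
\end{equation}
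If $\p\in\mathcal P_N$, Proposition \ref{prop:hol} and the Ascoli--Arzel\`a theorem show that $\nabla u$ has a representative satisfying
\begin{equation}\label{unithol}
|\nabla u(t,x)-\nabla u(s,y)|\le C(N,\p)\,\big(|t-s|^{\frac12}+|x-y|\big)^\alpha,\qquad\mbox{ in }Q_{1/4}.
\end{equation}
\vskip.2cm\noindent
{\bf Part 2: scale invariant estimates}. Let $u$, $\mathcal Q$, $\omega$ and $\Lambda$ be as in the Main Theorem, and set $\Lambda_1=16^{\max_ip_i}\,\Lambda$. Given $(t_1,x_1)\in\mathcal Q'$, consider
\[
\widetilde u(s,y)=\frac{u(t,x)-\operatorname{ess\,inf}_{\mathcal Q}u}{\omega},\qquad\mbox{ where }\ t=t_1+\frac{\omega^2}{\Lambda_1}\,s,\quad x_i=x_{1,i}+\frac{\omega}{\Lambda_1^{1/p_i}}\,y_i.
\]
We have $\omega^2/\Lambda_1\le\tau/16$ and $\omega/\Lambda_1^{1/p_i}\le R_i/16$. Thus this change of variables maps a neighborhood of $\overline{Q_2}$ into $\mathcal Q$. By Remark \ref{rem:scaling}, Part 1 applies to $\widetilde u$, and $\widetilde u_{y_i}=\Lambda_1^{-1/p_i}\,u_{x_i}$.

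As $(t_1,x_1)$ varies in $\mathcal Q'$, the interiors of the images of $Q_{1/4}$ cover $\mathcal Q'$. Hence \eqref{unitlip} gives \eqref{mainlip}. If $\p\in\mathcal P_N$, then \eqref{unithol} shows that $\nabla u$ is continuous in $\mathcal Q'$. Given two points of $\mathcal Q'$, we take the later one as $(t_1,x_1)$. If the other one belongs to the image of $Q_{1/4}$, then \eqref{mainhol} follows from \eqref{unithol}. Otherwise, the expression in parentheses in \eqref{mainhol} is bounded from below by a positive constant depending only on $\p$, and \eqref{mainhol} follows from \eqref{mainlip}. \qed

\begin{thebibliography}{99}

\bibitem{Am} P. Ambrosio, Gradient bounds for a widely degenerate orthotropic parabolic equation, NoDEA Nonlinear Differential Equations Appl. {\bf 33} (2026), Paper No. 105.

\bibitem{Bo} P. Bousquet, Another look to the orthotropic functional in the plane, Bruno Pini Math. Anal. Semin. {\bf 11} (2020).

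\bibitem{BB1} P. Bousquet, L. Brasco, $C^1$ regularity of orthotropic $p$-harmonic functions in the plane, Anal. PDE {\bf 11} (2018), 813--854.

\bibitem{BB2} P. Bousquet, L. Brasco, Lipschitz regularity for orthotropic functionals with nonstandard growth conditions, Rev. Mat. Iberoam. {\bf 36} (2020), 1989--2032.

\bibitem{BBL} P. Bousquet, L. Brasco, C. Leone, Singular orthotropic functionals with nonstandard growth conditions, Rev. Mat. Iberoam. {\bf 40} (2024); arXiv:2211.07308.

\bibitem{BBLV0} P. Bousquet, L. Brasco, C. Leone, A. Verde, On the Lipschitz character of orthotropic $p$-harmonic functions, Calc. Var. Partial Differential Equations {\bf 57} (2018); arXiv:1708.09739.

\bibitem{BBLV} P. Bousquet, L. Brasco, C. Leone, A. Verde, Gradient estimates for an orthotropic nonlinear diffusion equation, Adv. Calc. Var. {\bf 16} (2023), 705--730; arXiv:2105.04108.

\bibitem{Br} H. Brezis, How to recognize constant functions. Connections with Sobolev spaces, Russian Math. Surveys {\bf 57} (2002), 693--708.

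\bibitem{CGS} S. Ciani, M. Galeotti, I. Skrypnik, The weak Harnack inequality and the rigidity of the anisotropic Trudinger's equation, preprint (2026), arXiv:2607.26695.

\bibitem{CMV} S. Ciani, S. Mosconi, V. Vespri, Parabolic Harnack estimates for anisotropic slow diffusion, J. Anal. Math. {\bf 149} (2023), 611--642.

\bibitem{CF} M. Colombo, A. Figalli, Regularity results for very degenerate elliptic equations, J. Math. Pures Appl. {\bf 101} (2014), 94--117.

\bibitem{Dib} E. DiBenedetto, {\it Degenerate parabolic equations}, Springer, New York, 1993.

\bibitem{DF} E. DiBenedetto, A. Friedman, H\"older estimates for nonlinear degenerate parabolic systems, J. Reine Angew. Math. {\bf 357} (1985), 1--22.

\bibitem{DPV} E. Di Nezza, G. Palatucci, E. Valdinoci, Hitchhiker's guide to the fractional Sobolev spaces, Bull. Sci. Math. {\bf 136} (2012), 521--573.

\bibitem{Gia} M. Giaquinta, Growth conditions and regularity, a counterexample, Manuscripta Math. {\bf 59} (1987), 245--248.

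\bibitem{GLWZ} T. Guan, J. Liang, L. Wang, C. Zhou, Gradient continuity and H\"older estimates for degenerate orthotropic equations, preprint (2026), arXiv:2612.37038.

\bibitem{Ka} Y. Katgi, Sharp gradient regularity for planar orthotropic $p$-harmonic functions, preprint (2026), arXiv:2612.15237.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, {\it Linear and quasi-linear equations of parabolic type}, American Mathematical Society, Providence, 1968.

\bibitem{LOS} M. Lee, J. Ok, B. Stroffolini, $C^{1,\alpha}$ regularity for orthotropic equations with different exponents, preprint (2026), arXiv:2612.31183.

\bibitem{Lie} G. M. Lieberman, Gradient estimates for anisotropic elliptic equations, Adv. Differential Equations {\bf 10} (2005), 767--812.

\bibitem{MX} Miao, Xiao, $C^{1,\alpha}$-regularity of the planar orthotropic $p$-Laplacian equation, preprint (2026), arXiv:2612.16748.

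\bibitem{Sh} R. E. Showalter, {\it Monotone operators in Banach space and nonlinear partial differential equations}, American Mathematical Society, Providence, 1997.

\bibitem{TT} Al. S. Tersenov, Ar. S. Tersenov, Existence of Lipschitz continuous solutions to the Cauchy--Dirichlet problem for anisotropic parabolic equations, J. Funct. Anal. {\bf 272} (2017), 3965--3986.

\end{thebibliography}

\end{document}
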